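\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\db}{\bar\partial}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}

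\begin{document}

\title[The periodic Novikov-Veselov equation]{Strichartz estimates and sharp
well-posedness for the Novikov-Veselov equation on $\T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero energy Novikov-Veselov equation on $\T^2$ for data of mean
zero. An almost optimal bilinear Strichartz estimate yields local
well-posedness in $H^s$, with an analytic flow map, for all $s>-\frac12$. The
previous threshold was $-\frac15$. For small real data we then construct
coordinates in which the flow is a rotation, and obtain global well-posedness
in the full subcritical range $s>-1$. Both thresholds are optimal up to the
endpoint.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$, $\partial=\frac12(\partial_x-i\partial_y)$ and
$\db=\frac12(\partial_x+i\partial_y)$. This article deals with the Cauchy problem
\begin{equation}\label{NV}\tag{NV}
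\partial_tu+4(\partial^3+\db^3)u
=3\partial\big(u\,\db^{-1}\partial u\big)+3\db\big(u\,\partial^{-1}\db u\big),
\qquad u(0)=u_0\in H^s_0(\T^2),
\end{equation}
for the Novikov-Veselov equation at zero energy. The subscript $0$ stands for
vanishing mean. The equation arose in the spectral theory of doubly periodic
Schr\"odinger operators \cite{VN}. For functions of $x$ alone it is the KdV
equation $u_t+u_{xxx}=6uu_x$, and its scaling-critical exponent is $s=-1$.
Unlike KdV, it conserves neither the $L^2$-norm nor a positive energy, and on
$\R^2$ smooth solutions can blow up in finite time \cite{TT}. For the local
theory in the plane we refer to \cite{Ang,AG,CCR}, and for global solutions
obtained by inverse scattering to \cite{Perry,MP}.

Much less is known on the torus. Adams and Gr\"unrock \cite{AG} found that the
symmetrized nonlinearity contains the resonance function as a factor. Combining
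this with a bilinear Strichartz estimate, they proved local well-posedness in
$H_0^s(\T^2)$ for $s>-\frac15$. To our knowledge this is the best result to
date, and global existence has not been established for any neighborhood of zero
in a Sobolev space. The KdV equation shows how far one can hope to go. Its flow
map on $H^s_0(\T)$ is analytic for $s>-\frac12$ \cite{KPV}, but not of class
$C^3$ for $s<-\frac12$ \cite{B97}. It is continuous for $s\ge-1$, by the theorem
of Kappeler and Topalov \cite{KT}, and discontinuous for $s<-1$ \cite{Mol}. Both
negative results carry over to \eqref{NV}. We will show that \eqref{NV} has the
same two thresholds, the second one for small data.

Our starting point is a bilinear estimate. Let $U(t)$ be the linear group of
\eqref{NV}, and let $\Pi(u,v)$ be the product $uv$ with the exactly resonant
interactions removed (see Section \ref{prelim}).

\begin{theorem}\label{bil}
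For every $\epsilon>0$,
\[
\norm{\Pi(U(t)u_0,U(t)v_0)}_{L^2(\T\times\T^2)}
\lesssim_\epsilon\norm{u_0}_{H^\epsilon}\norm{v_0}_{L^2}.
\]
\end{theorem}

The proof follows the scheme by which Nowicki-Koth \cite{NK}, building on
Takaoka and Tzvetkov \cite{TaTz}, obtained an almost optimal $L^4$-estimate for
the Zakharov-Kuznetsov equation on $\R\times\T$. Centered at half of the output
frequency, the sum of two cubic phases becomes a quadratic polynomial. Its level
sets are small, except at certain degenerate outputs. There one abandons the
level set bound and applies the Cauchy-Schwarz inequality to a different grouping
of the variables. For \eqref{NV} the level sets are hyperbolas, as in \cite{AG},
and the degenerate ones are pairs of lines. We will see that the lines cause no
loss at all. Since the resonant interactions are absent from the nonlinearity,
this leads to the following result.

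\begin{theorem}\label{lwp}
Let $s\ge s_0>-\frac12$. For every $u_0\in H^s_0(\T^2)$ there are
$T=T(s,s_0,\norm{u_0}_{H^{s_0}_0})>0$ and a unique solution
$u\in Y^s_T\subset C([-T,T];H_0^s)$ of \eqref{NV}. The map $u_0\mapsto u$ is
analytic in a neighborhood of $u_0$, and real data yield real solutions.
\end{theorem}

Below $s=-\frac12$ no iteration scheme can succeed, and we turn to the integrable
structure. As in \cite{KT}, well-posedness then means that the flow of smooth
solutions extends continuously.

\begin{theorem}\label{gwp}
Let $-1<\sigma<-\frac12$ and $s\ge\sigma$. There is
$\epsilon_0=\epsilon_0(\sigma,s)>0$ such that the following holds on
\[
\mathcal U=\{u_0\in H^s_0(\T^2;\R)\ |\ \norm{u_0}_{H^\sigma_0}<\epsilon_0\}.
\]
\begin{enumerate}
\item[a)] Smooth data in $\mathcal U$ have global smooth solutions.
\item[b)] For every $T>0$, the flow map extends uniquely to a continuous map
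$\mathcal U\to C([-T,T];H^s_0)$. If $s>-\frac12$, it yields the solutions of
Theorem \ref{lwp}, which are therefore global.
\item[c)] If $s<0$, then $\sup_{t\in\R}\norm{u(t)}_{H^s_0}\le2\norm{u_0}_{H^s_0}$,
and $t\mapsto u(t)$ is almost periodic with values in $H^s_0$.
\end{enumerate}
\end{theorem}

The proof linearizes the flow by an Abel map on the Fermi curve of $-\Delta+u$.
This mechanism is classical for finite-gap solutions \cite{DKN,VN}. The
description of the curve as two sheets joined by small handles is due to
Krichever \cite{Kr} and to Feldman, Kn\"orrer and Trubowitz \cite{FKT}, for more
regular potentials. The reduction to $2\times2$ matrices is familiar from Hill's
equation \cite{KM}, and the overall strategy is that of \cite{KT}. Our
contribution is to carry out the construction in two dimensions with estimates
that involve only the $H^\sigma$-norm. We do not treat the endpoint exponents or
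data of nonzero mean, and for large data our only result is Theorem \ref{lwp}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

We identify $\Z^2$ with $\Lambda=\Z+i\Z$ and put $\jb{m}=(1+|m|^2)^{1/2}$. For
$p,q\in\C$ let
\[
E_{p,q}(x,y)=\exp\big(\tfrac i2(p(x-iy)+q(x+iy))\big),\qquad e_m=E_{m,\bar m}.
\]
Then $\partial E_{p,q}=\frac i2qE_{p,q}$ and $\db E_{p,q}=\frac i2pE_{p,q}$, and
Fourier series are written as $u=\sum_{m\in\Lambda}\hat u(m)e_m$. The group $U(t)$
has the symbol $e^{it\phi(\zeta)}$, where $\phi(\zeta)=\Re\zeta^3$. For
$\zeta=\zeta_1+\zeta_2$, the resonance function is
\[
R=\phi(\zeta)-\phi(\zeta_1)-\phi(\zeta_2)=3\Re(\zeta\zeta_1\zeta_2),
\]
and $\Pi$ is the bilinear operator with symbol $\mathbf 1_{\{R\ne0\}}$. The
right-hand side of \eqref{NV} equals $N(u,u)$, where $N$ has the symbol
\begin{equation}\label{null}
\frac{3i}2\Re\Big(\bar\zeta\Big(\frac{\bar\zeta_1}{\zeta_1}
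+\frac{\bar\zeta_2}{\zeta_2}\Big)\Big)
=iR\,\frac{\Re(\zeta_1\bar\zeta_2)}{|\zeta_1|^2|\zeta_2|^2}.
\end{equation}
This is the factorization observed in \cite{AG}.

\subsection{Function spaces}

The norms of $H^s$ and $H^s_0$ are $\norm{\jb m^s\hat u}_{\ell^2}$ and
$\norm{|m|^s\hat u}_{\ell^2}$. For functions on $\R\times\T^2$ with spatial mean
zero we write $\lambda=\tau-\phi(\zeta)$ and define
\begin{gather*}
\norm u_{X^{s,b}}=\norm{|\zeta|^s\jb\lambda^b\hat u}_{\ell^2_\zeta L^2_\tau},\qquad
\norm u_{Y^s}=\norm u_{X^{s,1/2}}+\norm{|\zeta|^s\hat u}_{\ell^2_\zeta L^1_\tau},\\
\norm F_{Z^s}=\norm F_{X^{s,-1/2}}
+\norm{|\zeta|^s\jb\lambda^{-1}\hat F}_{\ell^2_\zeta L^1_\tau}.
\end{gather*}
The space $Y_T^s$ consists of the restrictions to $[-T,T]$. Fix
$\psi\in C_c^\infty(\R)$ with $\psi=1$ on $[-1,1]$. We use the standard estimates
\cite{GTV,CKSTT}, which do not depend on the phase function:
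\begin{equation}\label{lin}
\norm{\psi U(t)u_0}_{Y^s}\lesssim\norm{u_0}_{H^s_0},\qquad
\Big\lVert\psi\int_0^tU(t-t')F(t')\,dt'\Big\rVert_{Y^s}\lesssim\norm F_{Z^s}.
\end{equation}
With $\psi_T=\psi(\cdot/T)$, we also have
\begin{equation}\label{time}
\norm{\psi_Tu}_{X^{s,b}}\lesssim T^{\frac12-b}\norm u_{Y^s},
\qquad 0\le b\le\tfrac12,\quad 0<T\le1.
\end{equation}
For $b=0$ this is H\"older's inequality. For $b=\frac12$ it follows from Young's
inequality and $\norm{\hat\psi_T}_{L^1}+\norm{\psi_T}_{H^{1/2}}\lesssim1$. The
other cases follow by interpolation.

\section{Bilinear Strichartz estimates}

If $\zeta=\zeta_1+\zeta_2$ and $z=\zeta_1-\zeta_2$, then
\begin{equation}\label{center}
\phi(\zeta_1)+\phi(\zeta_2)=\tfrac14\phi(\zeta)+\tfrac34\Re(\zeta z^2).
\end{equation}
We first count the lattice points on the nondegenerate level sets of this
polynomial. The argument is of a well-known type (compare \cite{B93,AG}).

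\begin{lemma}\label{count}
Let $\zeta\in\Lambda\setminus\{0\}$ and $c\ne0$, and let $B$ be any disc of radius
$M\ge1$. Then $\#\{z\in\Lambda\cap B\ |\ \Re(\zeta z^2)=c\}\lesssim_\epsilon M^\epsilon$
for every $\epsilon>0$.
\end{lemma}

\begin{proof}
Let $z_0$ be one of the points to be counted.

(i) \underline{$|z_0|>8M^3$}: If $z_0+a$ is another one, then $|a|\le2M$ and
$2\Re(\zeta z_0a)=-\Re(\zeta a^2)$. So the component of $a$ in the direction
$\overline{\zeta z_0}$ is at most $2M^2/|z_0|$ in size. The determinant of two such
vectors is an integer of size at most $8M^3/|z_0|<1$. Hence all the points are
collinear, and a hyperbola meets a line at most twice.

(ii) \underline{$|z_0|\le8M^3$}: We may assume that there is a solution
$z\ne\pm z_0$. Then $\zeta$ is a real multiple of $i(\bar z^2-\bar z_0^2)$. After
rescaling $\zeta$ and $c$, we may therefore assume $|\zeta|\lesssim M^6$. Write
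$\zeta=\xi+i\eta$ and $z=z_1+iz_2$. If $\xi=0$, the equation is $-2\eta z_1z_2=c$,
and the divisor bound applies. Otherwise it reads
\[
(\xi z_1-\eta z_2)^2-|\zeta|^2z_2^2=\xi c\ne0 .
\]
For nonzero integers $a_1,a_2,a_3$, the equation $a_1X^2+a_2Y^2=a_3$ has
$O_\epsilon((|a_1a_2a_3|K)^\epsilon)$ integer solutions with $|X|,|Y|\le K$
\cite[Lemma 3.5]{VW}. All our quantities are bounded by a power of $M$, so the
claim follows.
\end{proof}

The next proposition includes the degenerate level sets.

\begin{prop}\label{disc}
Let $a,b\in\ell^2(\Lambda)$ be nonnegative, with $a$ supported in a disc of radius
$M\ge1$. For $(\zeta,k)\in\Lambda\times\Z$ put
\[
C(\zeta,k)=\sum_{\substack{\zeta_1+\zeta_2=\zeta,\ R\ne0\\
\phi(\zeta_1)+\phi(\zeta_2)=k}}a(\zeta_1)b(\zeta_2).
\]
Then $\norm C_{\ell^2}\lesssim_\epsilon M^\epsilon\norm a_{\ell^2}\norm b_{\ell^2}$
for every $\epsilon>0$.
\end{prop}

\begin{proof}
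Note that $R\neq0$ forces $\zeta\ne0$.

(i) \underline{$k\ne\frac14\phi(\zeta)$}: By \eqref{center} and Lemma \ref{count},
the sum has $O(M^\epsilon)$ terms, and the Cauchy-Schwarz inequality gives the
bound.

(ii) \underline{$k=\frac14\phi(\zeta)$}: Now $R=\frac34\phi(\zeta)$, so only
outputs with $\phi(\zeta)\ne0$ occur. By \eqref{center}, both $\zeta_1$ and
$\zeta_2$ lie on one of the two lines $\ell=\frac\zeta2+\R d$ with
$\Re(\zeta d^2)=0$, $d\neq 0$.

We claim that such a line $\ell$ determines $\zeta$. Indeed, $\zeta$ lies on both
of the lines $2\ell$ and $\R i\bar d^{\,2}$. If they were equal, $2\ell$ would pass
through the origin. Then $\zeta\in\R d$, and $\Re(\zeta d^2)=0$ would give
$\phi(\zeta)=0$. So they meet in exactly one point, which we call $\zeta_\ell$.

It remains to estimate
\[
\sum_\ell\ \sum_{\zeta_1,\zeta_1'\in\ell\cap\Lambda}
a(\zeta_1)b(\zeta_2)a(\zeta_1')b(\zeta_2'),\qquad
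\zeta_2=\zeta_\ell-\zeta_1,\quad\zeta_2'=\zeta_\ell-\zeta_1'.
\]
Consider first the terms with $\zeta_1\ne\zeta_2'$, or equivalently
$\zeta_1'\ne\zeta_2$. We bound them by
$\frac12a(\zeta_1)^2b(\zeta_2')^2+\frac12a(\zeta_1')^2b(\zeta_2)^2$. The two
distinct points $\zeta_1,\zeta_2'$ determine $\ell$, hence $\zeta_\ell$, hence the
whole quadruple, and so do $\zeta_1',\zeta_2$. These terms therefore contribute at
most $\norm a^2_{\ell^2}\norm b_{\ell^2}^2$. The remaining terms equal
$(ab)(\zeta_1)\,(ab)(\zeta_2)$, and each pair $(\zeta_1,\zeta_2)$ occurs for at
most two lines. They contribute at most
$2\norm{ab}_{\ell^1}^2\le2\norm a_{\ell^2}^2\norm b^2_{\ell^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bil}]
Since $\phi$ is integer-valued, Plancherel's theorem on $\T\times\T^2$ applies.
Decompose $u_0$ dyadically and use Proposition \ref{disc} for each piece.
\end{proof}

\begin{rem}
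The estimate fails for the full product if $\epsilon<\frac12$, because functions
of $y$ alone are invariant under $U(t)$.
\end{rem}

We need a version in which the loss falls on the smallest of the three
frequencies. Let $\int_*$ denote integration and summation over
$\tau_0+\tau_1+\tau_2=0$ and $\zeta_0+\zeta_1+\zeta_2=0$, with all $\zeta_j\ne0$. Put
$\lambda_j=\tau_j-\phi(\zeta_j)$ and $\zeta_{\min}=\min_j|\zeta_j|$. Then
$|R|=|\lambda_0+\lambda_1+\lambda_2|$ is symmetric in the three indices.

\begin{cor}\label{tri}
For every $\epsilon>0$ there is $0<b<\frac12$ such that, for all $f_j\ge0$,
\[
\int_*\frac{\mathbf 1_{\{R\ne0\}}}{\zeta_{\min}^{\epsilon}}\,
\frac{f_0f_1f_2}{\jb{\lambda_1}^b\jb{\lambda_2}^b}
\lesssim\prod_{j=0}^2\norm{f_j}_{\ell^2L^2}.
\]
The same holds for any permutation of the indices.
\end{cor}

\begin{proof}
We may assume $\epsilon\le1$, and we put $\delta=\epsilon/3$. Suppose that $f_1$ is
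supported in a disc of radius $M$ in $\zeta_1$, and that $\jb{\lambda_j}\le L_j$ on
the support of $f_j$ for $j=1,2$. Let $J=\int_*\mathbf 1_{\{R\ne0\}}f_0f_1f_2$.

If $\lambda_1$ and $\lambda_2$ are confined to unit intervals, then
$\phi(\zeta_1)+\phi(\zeta_2)$ takes $O(1)$ values for each $\tau_0$. We apply the
Cauchy-Schwarz inequality in $\tau_1$ and then Proposition \ref{disc}, with
$a=\norm{f_1}_{L^2_\tau}$ and $b=\norm{f_2}_{L^2_\tau}$. Summing over the unit
intervals gives $J\lesssim M^\delta(L_1L_2)^{1/2}\prod\norm{f_j}$. The
Cauchy-Schwarz inequality alone gives
$J\lesssim M\min(L_1,L_2)^{1/2}\prod\norm{f_j}$. A geometric mean of the two bounds
is
\[
J\lesssim M^{2\delta}(L_1L_2)^{\frac12-\frac\delta4}\prod\norm{f_j}.
\]
By symmetry this also holds if $f_2$ is localized instead of $f_1$. If $f_0$ is
supported in $|\zeta_0|\le M$, we cut $f_1$ and $f_2$ into squares of side $M$.
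Each square interacts with $O(1)$ others, so the bound persists. Now sum over dyadic
$M\sim\zeta_{\min}$, $L_1$ and $L_2$, with $b=\frac12-\frac\delta8$.
\end{proof}

\section{Local well-posedness theory for NV}

Theorem \ref{lwp} rests on the following estimate.

\begin{prop}\label{nonlin}
For every $s>-\frac12$ there is $0<b<\frac12$ such that
\[
\norm{N(u_1,u_2)}_{Z^s}\lesssim
\norm{u_1}_{X^{s,1/2}}\norm{u_2}_{X^{s,b}}
+\norm{u_1}_{X^{s,b}}\norm{u_2}_{X^{s,1/2}}.
\]
The bound remains true if the symbol of $N$ is replaced by its modulus.
\end{prop}

\begin{proof}
Let $2\epsilon=s+\frac12$, and take $b$ from Corollary \ref{tri}. Put
\[
K=\frac{|\zeta_1||\zeta_2|}{|\zeta_0|}\ge\frac{\zeta_{\min}}2,\qquad
P=|\zeta_0||\zeta_1||\zeta_2|=K|\zeta_0|^2 .
\]
By \eqref{null}, the symbol of $N$ times
$|\zeta_0|^s|\zeta_1|^{-s}|\zeta_2|^{-s}$ is bounded by
\[
w=K^{-2\epsilon}|R|P^{-1/2},\qquad\text{where }
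|R|\lesssim\min\big(P,\max_j\jb{\lambda_j}\big).
\]
In particular,
$w\lesssim\mathbf 1_{\{R\ne0\}}\zeta_{\min}^{-\epsilon}\max_j\jb{\lambda_j}^{1/2}$.
Let $F_j=|\zeta_j|^s|\hat u_j|$. By duality we have to estimate $\int_*wF_0F_1F_2$
for two kinds of nonnegative test functions:
\[
F_0=\jb{\lambda_0}^{-1/2}f,\quad\norm f_{\ell^2L^2}\le1,\qquad\text{and}\qquad
F_0=\jb{\lambda_0}^{-1}g(\zeta_0),\quad\norm g_{\ell^2}\le1.
\]

(i) \underline{$\jb{\lambda_1}$ or $\jb{\lambda_2}$ is maximal}: By symmetry, let
it be $\jb{\lambda_1}$. Since $b<\frac12$, both kinds of test functions satisfy
$\norm{\jb{\lambda_0}^bF_0}_{\ell^2L^2}\lesssim1$. Corollary \ref{tri}, with the
weights on the indices $0$ and $2$, gives the bound
$\norm{u_1}_{X^{s,1/2}}\norm{u_2}_{X^{s,b}}$.

(ii) \underline{$\jb{\lambda_0}$ is maximal}: For the first kind, Corollary
\ref{tri} directly gives $\norm{u_1}_{X^{s,b}}\norm{u_2}_{X^{s,b}}$. For the second
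kind, we restrict to $K\sim K_0$ with $K_0\gtrsim1$ dyadic, and set
$P_0=K_0|\zeta_0|^2$. Then
\[
wF_0\lesssim K_0^{-\epsilon}\,\mathbf 1_{\{R\ne0\}}\zeta_{\min}^{-\epsilon}f_0,
\qquad
f_0=g(\zeta_0)\frac{\min(P_0,\jb{\lambda_0})}{P_0^{1/2}\jb{\lambda_0}} .
\]
Integrating in $\lambda_0$ shows that $\norm{f_0}_{\ell^2L^2}\lesssim1$. We apply
Corollary \ref{tri} and sum over $K_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lwp}]
We use Proposition \ref{nonlin} at the level $s_0$, the inequality
$|\zeta_0|^{s-s_0}\lesssim|\zeta_1|^{s-s_0}+|\zeta_2|^{s-s_0}$, and \eqref{time}.
This gives
\[
\norm{N(\psi_Tu_1,\psi_Tu_2)}_{Z^s}\lesssim T^{\frac12-b}
\big(\norm{u_1}_{Y^s}\norm{u_2}_{Y^{s_0}}+\norm{u_1}_{Y^{s_0}}\norm{u_2}_{Y^s}\big).
\]
Choose $\theta>0$ with $\theta\norm{u_0}_{H^s_0}\le\norm{u_0}_{H^{s_0}_0}$. By
\eqref{lin}, the map
\[
u\mapsto\psi U(t)u_0+\psi\int_0^tU(t-t')N(\psi_Tu,\psi_Tu)\,dt'
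\]
is a contraction on a ball of radius $C\norm{u_0}_{H^{s_0}_0}$ for the norm
$\norm\cdot_{Y^{s_0}}+\theta\norm\cdot_{Y^s}$, provided that
$T^{1/2-b}\norm{u_0}_{H_0^{s_0}}$ is small. Uniqueness in $Y^s_T$ follows from the
same estimate on short intervals. The map is quadratic, so its fixed point depends
analytically on $u_0$. Finally, the equation is invariant under complex
conjugation.
\end{proof}

In particular, a solution with smooth data exists and stays smooth for as long as
its $H^{-1/4}$-norm is bounded.

\section{Global well-posedness theory for NV}

Fix $-1<\sigma<-\frac12$ and $r=\frac1{50}$. Throughout this section,
$u\in H^\sigma_0$ may be complex-valued, and $\rho=\norm u_{H^\sigma_0}<\rho_0$ with
$\rho_0$ sufficiently small. Implicit constants, and $\rho_0$, depend only on
$\sigma$ and on the exponent $s$ under consideration. The objects below are built
from uniformly convergent series, contour integrals and contractions. They
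therefore depend holomorphically on $u$.

\subsection{The Fermi curve}

Splitting the sum into $|n|\le\frac12|m|$, $|n|\ge2|m|$ and the rest shows that
\begin{equation}\label{sum}
\sum_{n\in\Lambda}\jb n^{2s}\jb{n-m}^{-2}\lesssim\jb m^{2s}\log(2+|m|),
\qquad-1<s<0 .
\end{equation}
We introduce
\[
g_n(m)=\frac1{\jb m\jb{m-n}},\qquad
\alpha_n=\sum_mg_n(m)\big(|\hat u(m)|^2+|\hat u(-m)|^2\big),
\]
and, for $n\ne0$,
\[
\beta_n=\frac{|\hat u(n)|+|\hat u(-n)|+\alpha_n}{|n|},\qquad
\gamma_n=\frac{\alpha_n}{|n|}+\rho\beta_n .
\]
We also put $\beta_0=\rho$ and $\gamma_0=\rho^2$. For $\sigma\le s<0$, Minkowski's
inequality and \eqref{sum} give
\[
\norm{\jb n^s\alpha_n}_{\ell^2}
\lesssim\sum_m|\hat u(m)|^2\jb m^{s-1}\log(2+|m|)\lesssim\rho\norm u_{H^s_0}.
\]
Consequently,
\begin{equation}\label{bg}
\norm{\jb n^{s+1}\beta_n}_{\ell^2}\lesssim\norm u_{H^s_0},\qquad
\norm{\jb n^{s+1}\gamma_n}_{\ell^2}\lesssim\rho\norm u_{H^s_0}.
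\end{equation}
In particular, $\alpha_n\lesssim\rho^2\jb n$, $\gamma_n\lesssim\beta_n\lesssim\rho$
and $\sum\beta_n^2\lesssim\rho^2$.

Let $\Lc=-\Delta+u$. A \emph{Bloch solution} at $(p,q)\in\C^2$ is a solution of
$\Lc\Psi=0$ of the form $\Psi=E_{p,q}\chi$ with $\chi\in H^{2+\sigma}(\T^2)$. This
means that $\Lc_{p,q}\chi=0$, where $\Lc_{p,q}$ is the sum of $u$ and the Fourier
multiplier $(m+p)(\bar m+q)$. The \emph{Fermi curve} is the set of all $(p,q)$ with
a nontrivial Bloch solution. The points $(p,q)$ and $(p+n,q+\bar n)$ have the same
Bloch solutions and will be identified. We work in three kinds of regions, each
with an index $n\in\Lambda$ and a set $\mathcal E$ of exceptional modes:
\begin{enumerate}
\item[(A)] $|p|\le\frac12$, $|q+\bar n|\le\frac12$, and $\mathcal E=\{0,n\}$;
\item[(B)] $|p|\le\frac12$, $\dist(q,\Lambda)\ge\frac r2$, and $\mathcal E=\{0\}$,
where $-\bar n$ is a lattice point nearest to $q$;
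\item[(C)] $|q|\le\frac12$, $\dist(p,\Lambda)\ge\frac r2$, and $\mathcal E=\{0\}$,
where $-n$ is a lattice point nearest to $p$.
\end{enumerate}
Let $G$ be the multiplier $\mathbf 1_{\{m\notin\mathcal E\}}(m+p)^{-1}(\bar m+q)^{-1}$.
In each region, $|G(m)|\lesssim g_n(m)$.

\begin{lemma}\label{red}
In each of these regions, the functions $\chi_b=(1+Gu)^{-1}e_b$, $b\in\mathcal E$,
belong to $H^{2+\sigma}$ and satisfy
$\norm{\hat\chi_b-\hat e_b}_{\ell^1}\lesssim\rho$. The kernel of $\Lc_{p,q}$
consists of the sums $\sum x_b\chi_b$ with $\Mc x=0$, where
\[
\Mc_{ab}=(a+p)(\bar a+q)\delta_{ab}+\hat u(a-b)-S_{ab},\qquad
|S_{ab}|\lesssim\alpha_n,\qquad a,b\in\mathcal E .
\]
All these quantities are holomorphic in $(p,q)$.
\end{lemma}

\begin{proof}
Let $V=H^{2+\sigma}+e_nH^{2+\sigma}$ and $V'=H^\sigma+e_nH^\sigma$, with the norms of
sum spaces. Since $2+\sigma>1$, multiplication by $u$ maps $V$ to $V'$ with norm
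$O(\rho)$, and $V$ embeds into $\mathcal F\ell^1$ uniformly in $n$. Next,
\[
\min(\jb m,\jb{m-n})^{2+\sigma}g_n(m)\le\min(\jb m^\sigma,\jb{m-n}^\sigma),
\]
because $1+\sigma>0$. Splitting into $|m|\le|m-n|$ and $|m|>|m-n|$, we see that
$G:V'\to V$ is bounded uniformly in $n$. So the Neumann series for $\chi_b$
converges in $V$, which proves the first claim.

The equation $\Lc_{p,q}\chi=0$ holds in the modes outside $\mathcal E$ if and only if
$\chi=\sum\hat\chi(b)\chi_b$. In the modes of $\mathcal E$ it then becomes $\Mc x=0$,
where $S_{ab}$ is the $a$-th Fourier coefficient of $-\sum_{k\ge1}u(-Gu)^ke_b$.

To estimate $S_{ab}$, consider the matrix
$g_n(m)^{1/2}|\hat u(m-m')|g_n(m')^{1/2}$. By the Cauchy-Schwarz inequality,
\[
\sum_mg_n(m)g_n(m+d)\le\sum_m\jb m^{-2}\jb{m+d}^{-2}\lesssim\jb d^{2\sigma},
\]
where we used \eqref{sum} with an exponent in $(-1,\sigma)$. So the matrix has
Hilbert-Schmidt norm $O(\rho)$. The vectors $g_n^{1/2}\hat u(a-\cdot)$ and
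$g_n^{1/2}\hat u(\cdot-b)$ have $\ell^2$-norm at most $\alpha_n^{1/2}$. Hence the
$k$-th term of $S_{ab}$ is $O((C\rho)^{k-1}\alpha_n)$.
\end{proof}

In region (B), $\Mc=pq-S_{00}$ is a scalar and $|S_{00}|\lesssim\rho^2|q|$. By
Rouch\'e's theorem it has exactly one zero $p=\mu(q)$, which is simple, holomorphic
in $q$, and of size $O(\rho^2)$. In the same way, the curve is a graph $q=\nu(p)$
in region (C). We call these graphs the \emph{first} and the \emph{second sheet}.
The Bloch solutions on the sheets, and in region (A) with $n=0$, do not vanish at
the origin $(x,y)=(0,0)$, because $\chi_0(0,0)=1+O(\rho)$.

In region (A) we use the coordinates $p$ and $w=q+\bar n$. For $|w|\ge\frac r2$ the
curve is given by $p=\mu_n(w):=\mu(w-\bar n)$. For $|p|\ge\frac r2$, our
identification shows that it is given by $w=\nu_n(p):=\nu(p+n)$. The next lemma
describes the part in between.

\begin{lemma}\label{neck}
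For every $n\in\Lambda$ there are a number $I_n=O(\beta_n^2)$ and holomorphic
functions $Z_1=p+O(\gamma_n)$ and $Z_2=w+O(\gamma_n)$ on the bidisc
$|p|,|w|<\frac1{10}$ with the following properties.
\begin{enumerate}
\item[a)] In the bidisc, the curve is given by $Z_1Z_2=I_n$. The objects $I_n$,
$Z_1$, $Z_2$ are determined by $\mu$ and $\nu$.
\item[b)] If $n\ne0$, there is exactly one point $P_n=(p_n,w_n)$ in the bidisc at
which a nontrivial Bloch solution vanishes at the origin. Moreover,
\begin{gather}
p_n=-\frac{\hat u(-n)}{\bar n}+O(\gamma_n),\qquad
w_n=\frac{\hat u(n)}n+O(\gamma_n),\label{Pn}\\
I_n=-\frac{\hat u(n)\hat u(-n)}{|n|^2}+O(\beta_n\gamma_n).\label{In}
\end{gather}
For $n=0$ we have $I_0=\sum_{m\neq0}\hat u(m)\hat u(-m)|m|^{-2}+O(\rho^3)$.
\item[c)] If $I_n\ne0$, this part of the curve is smooth and the Bloch solutions
form a holomorphic line bundle over it. If also $n\ne0$, evaluation at the origin
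has a simple zero at $P_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $D=\det\Mc/(q(n+p))$ if $n\ne0$, and $D=\Mc$ if $n=0$. By Lemma \ref{red},
$D=pw+O(\gamma_n)$. Write $p=X+Y$ and $w=X-Y$, so that $pw=X^2-Y^2$. For
$|Y|\le\frac17$, the function $D$ has two zeros in $|X|<\frac14$. Their symmetric
functions are given by contour integrals over $|X|=\frac14$. Hence the zeros are
the roots of
\[
(X-a(Y))^2=d(Y),\qquad a=O(\gamma_n),\quad d=Y^2+O(\gamma_n),
\]
with $a$ and $d$ holomorphic. The same argument in the variable $Y$ gives
$d=((Y-Y_0)^2+I_n)\,e(Y)^2$ on $|Y|\le\frac18$, where $Y_0$, $I_n$ and $e-1$ are
$O(\gamma_n)$. We set
\[
Z_1=\frac{X-a(Y)}{e(Y)}+(Y-Y_0),\qquad Z_2=\frac{X-a(Y)}{e(Y)}-(Y-Y_0).
\]
The maximum principle in $X$ then gives $D=(1+O(\gamma_n))(Z_1Z_2-I_n)$. For
$|Y|=\frac18$ the two zeros lie on the sheets. Thus $\mu$ and $\nu$ determine $a$
and $d$ on this circle, and hence everywhere.

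b) Let $n\ne0$ and $c=\chi_0(0,0)/\chi_n(0,0)=1+O(\rho)$. Up to a factor, the only
combination of $\chi_0$ and $\chi_n$ that vanishes at the origin is
$\chi_0-c\chi_n$. We have
\begin{equation}\label{Xi}
\Mc\binom1{-c}=\binom{q\,(p-\Xi_1)}{-c(n+p)(w-\Xi_2)},
\end{equation}
where
\[
\Xi_1=\frac{S_{00}+c(\hat u(-n)-S_{0n})}{w-\bar n},\qquad
\Xi_2=\frac{S_{nn}+c^{-1}(\hat u(n)-S_{n0})}{n+p}.
\]
The map $\Xi=(\Xi_1,\Xi_2)$ is holomorphic and $O(\beta_n)$ in region (A). By
Cauchy's estimates it is a contraction of the bidisc. Its fixed point $P_n$ is
$O(\beta_n)$, and inserting this bound into $\Xi$ gives \eqref{Pn}. Then
\eqref{In} and the bound $I_n=O(\beta_n^2)$ follow from $I_n=Z_1(P_n)Z_2(P_n)$. For
$n=0$, evaluate the factorization of $D$ at $p=w=0$. This gives
$I_0=S_{00}+O(\rho^4)$ there, and the first term of the series for $S_{00}$ is the
stated sum.

c) The map $(Z_1,Z_2)$ is close to the identity, so $dD\ne0$ on the curve when
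$I_n\ne0$. For $n\ne0$ this forces $\Mc\ne0$, and the columns of the adjugate
matrix give local holomorphic sections of the kernel. Near $P_n$, write such a
section as $(1,-c)+(0,f)$. Then $f$ is a nonvanishing multiple of the value at the
origin, and \eqref{Xi} is $O(|f|)$ along the curve. Since \eqref{Xi} has an
invertible differential at $P_n$, the zero of $f$ is simple.
\end{proof}

We call the part of the curve in $|p|,|w|\le r$ the \emph{neck} $\Nc_n$. If
$I_n\ne0$, it is a compact bordered Riemann surface on which $Z_1$ and $Z_2$ have
no zeros. Its boundary consists of the circle $|w|=r$ on the first sheet and the
circle $|p|=r$ on the second.

\subsection{Conservation laws}

For smooth $u$ put $v=\db^{-1}\partial u$, $\tilde v=\partial^{-1}\db u$ and
\[
A=-4\partial^3+3v\partial-4\db^3+3\tilde v\db .
\]
From $\Lc=-4\partial\db+u$ and $\db v=\partial u$ we compute
\[
[\Lc,-4\partial^3+3v\partial]=3(\partial v)\Lc+4\partial^3u-3\partial(uv),
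\]
and similarly for the other half of $A$. So every smooth solution of \eqref{NV}
satisfies Manakov's relation \cite{Man}
\begin{equation}\label{man}
[\Lc,A]=-u_t+3(\partial v+\db\tilde v)\Lc .
\end{equation}
In particular, $\Lc\Psi=0$ implies $\Lc A\Psi=-u_t\Psi$.

\begin{prop}\label{cons}
Let $u$ be a smooth solution with $\norm{u(t)}_{H_0^\sigma}<\rho_0$ on a time
interval. Then $\mu$, $\nu$, and hence all $I_n$, $Z_1$, $Z_2$, do not depend on $t$.
\end{prop}

\begin{proof}
Fix $(p,q)$ in region (B), and let $(f,g)$ denote the mean of $fg$. The transpose
of $\Lc_{p,q}$ is $\Lc_{-p,-q}$. Let $\chi$ and $\chi^*$ be the functions $\chi_0$
at $(p,q)$ and at $(-p,-q)$. They have mean one, and $\Lc_{p,q}\chi$ and
$\Lc_{-p,-q}\chi^*$ are both equal to the constant $\Mc=(\chi^*,\Lc_{p,q}\chi)$. It
follows that $\partial_t\Mc=(\chi^*,u_t\chi)$. At $p=\mu(q)$, \eqref{man} shows that
$u_t\chi$ lies in the range of $\Lc_{p,q}$, while $\chi^*$ lies in the kernel of the
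transpose. So $\partial_t\Mc=0$ there. The zero is simple, and hence
$\partial_t\mu=0$. The argument for $\nu$ is the same.
\end{proof}

\begin{cor}\label{apriori}
Let $\sigma\le s<0$, and let $u_0$ be smooth, real and sufficiently small in
$H^\sigma_0$. Then the solution is global, and for all $t\in\R$
\[
\norm{u(t)}_{H^\sigma_0}\le2\norm{u_0}_{H^\sigma_0},\qquad
\norm{u(t)}_{H^s_0}\le2\norm{u_0}_{H^s_0}.
\]
\end{cor}

\begin{proof}
For real $u$, \eqref{In} and \eqref{bg} give
\[
\sum_{n\ne0}|n|^{2s+2}|I_n|=(1+O(\rho))\norm u_{H^s_0}^2 ,
\]
and the left-hand side is conserved. With the exponent $\sigma$, a continuity
argument yields the first bound on the maximal interval of existence. The second
bound follows, for $s$ as well as for the exponent $-\frac14$. By Theorem
\ref{lwp}, the solution is global.
\end{proof}

\subsection{Linearizing coordinates}

The Fermi curve stays fixed, while the points $P_n$ move on it. To follow them,
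we construct holomorphic differentials on the curve. Fix $j\in\Lambda\setminus\{0\}$
and put
\[
c_j=1,\quad c_0=-1,\quad c_n=0\ \text{ otherwise},\qquad
W(n)=\frac{|j|}{\jb n\jb{n-j}} .
\]
We will use the elementary bounds
\begin{equation}\label{W}
\begin{gathered}
\jb n^{-2}+\jb{n-j}^{-2}\lesssim W(n)\lesssim\jb n^{-1}+\jb{n-j}^{-1},\\
W(n)\lesssim|j|^2\jb n^{-2},\qquad W(m)\lesssim\jb{n-m}^2W(n).
\end{gathered}
\end{equation}
Here and below, implicit constants do not depend on $j$ unless indicated.

\begin{lemma}\label{diff}
There are holomorphic functions $h_n$, $k_n$ on the disc of radius $2r$ about $0$,
and holomorphic differentials $\omega^1(q)\,dq$ on $\dist(q,\Lambda)\ge r$ and
$\omega^2(p)\,dp$ on $\dist(p,\Lambda)\ge r$. They are determined by $\mu$ and $\nu$
and have the following properties.
\begin{enumerate}
\item[a)] $h_n(0)=k_n(0)=0$ and $|h_n'|+|k_n'|\lesssim W(n)$. Moreover,
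$|\omega^1(q)|\lesssim|j|^2\jb q^{-2}$ and $|\omega^2(p)|\lesssim|j|^2\jb p^{-2}$.
\item[b)] If $I_n\ne0$, the holomorphic differential
\[
\omega_n=c_n\frac{dZ_2}{Z_2}+dh_n(p)+dk_n(w)
\]
on $\Nc_n$ agrees with $\omega^1dq$ and $\omega^2dp$ on the two boundary circles.
\item[c)] The series
\[
\Omega_j(u)=-\frac1{4\pi}\sum_n\Big(\oint_{|q+\bar n|=r}q^3\omega^1\,dq
+\oint_{|p-n|=r}p^3\omega^2\,dp\Big)
\]
converges absolutely and uniformly for $\rho<\rho_0$. In particular, $\Omega_j$ is
continuous on this ball of $H_0^\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $h_n$ and $k_n$, we define on the annuli $\frac r2\le|w|\le3r$ and
$\frac r2\le|p|\le3r$ the functions
\begin{align*}
f_n(w)&=c_n\log\frac{Z_2(\mu_n(w),w)}w+h_n(\mu_n(w)),\\
\tilde f_n(p)&=-c_n\log\frac{Z_1(p,\nu_n(p))}p+k_n(\nu_n(p)).
\end{align*}
Since $dZ_2/Z_2=-dZ_1/Z_1$ on the curve, we have
\[
\omega_n=c_n\frac{dw}w+dk_n+df_n\ \text{ on }|w|=r,\qquad
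\omega_n=-c_n\frac{dp}p+dh_n+d\tilde f_n\ \text{ on }|p|=r.
\]
Split the Laurent series as $f_n=f_n^++f_n^-$, where $f_n^-$ contains the negative
powers, and do the same for $\tilde f_n$. We put
\[
\omega^1(q)=\sum_m\Big(\frac{c_m}{q+\bar m}+(f_m^-)'(q+\bar m)\Big),\qquad
\omega^2(p)=\sum_m\Big(\frac{-c_m}{p-m}+(\tilde f_m^-)'(p-m)\Big).
\]
Then b) holds as soon as, for all $n$ and all $|p|,|w|<2r$,
\begin{equation}\label{system}
\begin{aligned}
k_n'(w)&=-(f_n^+)'(w)+\sum_{m\ne n}
\Big(\frac{c_m}{w+\bar m-\bar n}+(f_m^-)'(w+\bar m-\bar n)\Big),\\
h_n'(p)&=-(\tilde f_n^+)'(p)+\sum_{m\ne n}
\Big(\frac{-c_m}{p+n-m}+(\tilde f_m^-)'(p+n-m)\Big).
\end{aligned}
\end{equation}
This is an inhomogeneous linear system for the functions $h_n'$ and $k_n'$.

Let $x_n=\sup|h_n'|+\sup|k_n'|$. On the annulus, Lemma \ref{neck} gives
$Z_1=I_n/Z_2=O(\beta_n^2)$ along the curve. Hence $\mu_n=O(\beta_n)$. Moreover,
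$\mu_n=\mu_n^0+O(\beta_n^2)$, where $\mu_n^0$ is defined by $Z_1(\mu_n^0(w),w)=0$
and is holomorphic in the whole disc $|w|\le3r$. The function $h_n\circ\mu_n^0$ has
no negative powers, and the logarithm in $f_n$ is $O(\rho)$. Cauchy's formula
therefore gives
\begin{equation}\label{pm}
\begin{aligned}
|(f_n^+)'(w)|&\lesssim\rho|c_n|+\beta_nx_n&&\text{for }|w|<2r,\\
|(f_n^-)'(w)|&\lesssim(\rho|c_n|+\beta_n^2x_n)|w|^{-2}&&\text{for }|w|\ge r .
\end{aligned}
\end{equation}
The same bounds hold for $\tilde f_n$.

We solve \eqref{system} in the Banach space with norm $\sup_nx_n/W(n)$. The poles
with the residues $c_j$ and $c_0$ add up to $O(W(n))$, because $c_j+c_0=0$. By
\eqref{W}, the other inhomogeneous terms are $O(W(n))$ as well. Also by \eqref{W},
\[
\beta_nW(n)+\sum_m\frac{\beta_m^2W(m)}{\jb{n-m}^2}
\lesssim\Big(\rho+\sum_m\beta_m^2\Big)W(n)\lesssim\rho W(n),
\]
so the linear part has norm $O(\rho)$. Thus \eqref{system} has a unique solution,
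and $x_n\lesssim W(n)$. The same estimates show that $\omega^1$ and $\omega^2$ are
$O(W(n))$ at points whose nearest lattice point is $-\bar n$ and $n$, respectively.
This proves a) and b).

For $n\ne0,j$, only $(f_n^-)'$ and $(\tilde f_n^-)'$ contribute to the $n$-th term
of $\Omega_j$. Both are derivatives, so the constant terms of $(w-\bar n)^3$ and
$(p+n)^3$ drop out. By \eqref{pm} and \eqref{W}, the $n$-th term is therefore
$O(\jb n^2\beta_n^2W(n))=O(|j|^2\beta_n^2)$. Since $\sigma+1>0$, c) follows from
\eqref{bg}.
\end{proof}

With $Z_2$ taken from the $j$-th neck, we now define
\begin{equation}\label{Theta}
\Theta_j(u)=j\,Z_2(P_j)\exp\Big(\sum_{n\ne0}\big(h_n(p_n)+k_n(w_n)\big)\Big),
\qquad\Theta(u)=\sum_{j\ne0}\Theta_j(u)e_j .
\end{equation}
By \eqref{W}, \eqref{bg} and \eqref{sum}, the exponent is bounded by a multiple of
\[
\sum_nW(n)\beta_n\lesssim\norm{\jb n^{\sigma+1}\beta_n}_{\ell^2}
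\norm{\jb n^{-\sigma-1}W(n)}_{\ell^2}\lesssim\rho ,
\]
uniformly in $j$. For fixed $j$ the series converges uniformly in $u$, so
$\Theta_j$ is holomorphic. By \eqref{Pn} we have
$\Theta_j(u)=\hat u(j)+O(|j|\gamma_j)$. Hence
\begin{equation}\label{near}
\norm{\Theta(u)-u}_{H^s_0}\lesssim\norm u_{H^\sigma_0}\norm u_{H^s_0},
\qquad\sigma\le s<0 .
\end{equation}

\begin{prop}\label{abel}
Let $u$ be as in Proposition \ref{cons}, on an interval containing $0$, and suppose
that $I_n\ne0$ for all $n\in\Lambda$. Then
$\Theta_j(u(t))=e^{t\Omega_j(u_0)}\Theta_j(u_0)$ for all $j\ne0$.
\end{prop}

\begin{proof}
By Proposition \ref{cons}, the sheets, the necks and the differentials of Lemma
\ref{diff} do not depend on $t$. Bloch solutions are smooth by elliptic regularity.
If $\Psi$ is a nontrivial one at the point $P$ of the curve, let
\[
\Phi(P,t)=\frac{(A\Psi)(0,0)}{\Psi(0,0)} .
\]
This does not depend on the choice of $\Psi$. By Lemma \ref{neck}, $\Phi$ is
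holomorphic on the sheets and on the necks, except for possible poles at the points
$P_n$, $n\ne0$.

(i) \underline{Motion of $P_n$}: Near $P_n$, choose a nontrivial Bloch solution
$\Psi(P,t)$ that is holomorphic in $P$ and $C^1$ in $t$. Differentiating
$\Lc\Psi=0$ and using \eqref{man}, we get $\Lc(\Psi_t-A\Psi)=0$. The kernel is
one-dimensional, so $\Psi_t=A\Psi+c\Psi$ with $c$ holomorphic in $P$. The value $f$
of $\Psi$ at the origin thus satisfies $f_t/f=\Phi+c$. It has a simple zero at
$P_n(t)$, and differentiating $f(P_n(t),t)=0$ gives
\begin{equation}\label{dub}
\omega_n(\dot P_n)=-\Res_{P_n}\big(\tfrac{f_t}f\,\omega_n\big)
=-\Res_{P_n}(\Phi\,\omega_n).
\end{equation}

(ii) \underline{Behavior at infinity}: For $K\in\mathbb N$ let $Q_K$ be the square
$|\Re z|,|\Im z|\le K+\frac12$. Consider $q\in\partial Q_K$ on the first sheet. In
this step, constants may depend on $j$ and on higher norms of $u$, and they are
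uniform on compact time intervals.

We have $|G(m)|\lesssim K^{-1}$, so $Gu$ has norm $O(K^{-1})$ on every $H^k$. Hence
$S_{00}=O(K^{-1})$, $p=\mu(q)=O(K^{-2})$ and
$G(m)=(mq)^{-1}+O(\jb mK^{-2})$. With $\kappa=\frac i2q$, this gives
\[
\chi_0=1+\frac{\db^{-1}u}{4\kappa}+O(K^{-2})\qquad\text{in }C^3(\T^2).
\]
In particular, $\partial\chi_0=v/(4\kappa)+O(K^{-2})$. Therefore
\[
\Phi=-4\kappa^3-12\kappa^2\partial\chi_0(0,0)+3\kappa v(0,0)+O(1)
=\tfrac i2q^3+O(1).
\]
In the same way, $\Phi=\frac i2p^3+O(1)$ for $p\in\partial Q_K$ on the second sheet.

(iii) \underline{The residue theorem}: Let $K\ge|j|$. We apply the residue theorem
on each neck $\Nc_n$ with $n\in Q_K$, and on each sheet over $Q_K$ with the discs of
radius $r$ about the lattice points removed. By Lemma \ref{diff} b), the integrals
over the small circles cancel. Using \eqref{dub}, we obtain
\[
\sum_{n\in Q_K\setminus\{0\}}\omega_n(\dot P_n)
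=-\frac1{2\pi i}\Big(\oint_{\partial Q_K}\Phi\,\omega^1dq
+\oint_{\partial Q_K}\Phi\,\omega^2dp\Big).
\]
On $\partial Q_K$, both $\omega^1$ and $\omega^2$ are $O(K^{-2})$. So replacing
$\Phi$ by $\frac i2q^3$ and $\frac i2p^3$ causes an error $O(K^{-1})$. After this
replacement, Cauchy's theorem turns the right-hand side into the partial sum of
$\Omega_j$ over $Q_K$. The left-hand side is the logarithmic time derivative of
\eqref{Theta}, with the sum restricted to $Q_K$. We integrate in $t$ and let
$K\to\infty$.
\end{proof}

\begin{rem}
For $u=0$ we have $\omega^1=(q+\bar j)^{-1}-q^{-1}$ and
$\omega^2=p^{-1}-(p-j)^{-1}$. This gives $\Omega_j(0)=i\phi(j)$, the linear frequency.
\end{rem}

\subsection{GWP for NV}

We can now combine the results of this section.

\begin{proof}[Proof of Theorem \ref{gwp}]
Part a) is contained in Corollary \ref{apriori}. For $s>-\frac12$, approximate
$u_0\in\mathcal U$ by smooth data. Theorem \ref{lwp} and Corollary \ref{apriori}
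give a uniform bound for the solution in $H^{s_0}$, where $s_0=\min(s,-\frac14)$.
Iterating Theorem \ref{lwp} then proves b) in this range. It remains to prove b)
and c) for $\sigma\le s<0$. Uniqueness of the extension is clear from the density
of smooth data.

(i) \underline{Inversion of $\Theta$}: For $\theta\ge0$ let
$\norm u_*=\norm u_{H^\sigma_0}+\theta\norm u_{H^s_0}$. By \eqref{near},
$\norm{\Theta(u)-u}_*\le C\norm u_*^2$ for $\norm u_*<\rho_0$, with $C$ independent of
$\theta$. We apply Cauchy's estimates on complex lines. They show that
$\Theta-\mathrm{id}$ has Lipschitz constant at most $\frac12$ on a ball
$\norm u_*<\rho_1$, with $\rho_1$ independent of $\theta$. So $\Theta$ is injective
there and has a Lipschitz inverse on the ball of radius $\rho_1/2$. By the case
$\theta=0$, this inverse does not depend on $\theta$.

Take $\epsilon_0\le\rho_1/8$ so small that Corollary \ref{apriori} applies. Given
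$u_0\in\mathcal U$, we choose $\theta>0$ with $\norm{u_0}_*<\rho_1/4$. Then
$\norm{\Theta(u_0)}_*<\rho_1/2$. If $u_0$ is smooth, also $\norm{u(t)}_*<\rho_1/2$
for all $t$.

(ii) \underline{Generic smooth data}: Each $I_n$ is real analytic on the convex set
$\mathcal U\cap C^\infty$. By Lemma \ref{neck} b), it does not vanish identically, as
one sees by testing on small multiples of a cosine. By Baire's theorem, the data with
$I_n\ne0$ for all $n$ are dense in $\mathcal U\cap C^\infty$ for the
$C^\infty$-topology.

For such data $Z_2(P_j)\ne0$, and so $\Theta_j(u_0)\ne0$. Since $\Theta_j(u(t))$ is
bounded for $t\in\R$, Proposition \ref{abel} forces $\Re\Omega_j(u_0)=0$. By
continuity, $\Omega_j$ is purely imaginary on all of $\mathcal U$. For generic smooth
data, Proposition \ref{abel} now reads
\begin{equation}\label{flow}
u(t)=\Theta^{-1}\Big(\sum_{j\ne0}e^{t\Omega_j(u_0)}\Theta_j(u_0)e_j\Big).
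\end{equation}

(iii) \underline{General data}: The rotation in \eqref{flow} preserves $\norm\cdot_*$.
So the right-hand side is defined for all $u_0\in\mathcal U$ and $t\in\R$. The map
$\Theta$ is continuous in $H^s_0$, each $\Omega_j$ is continuous, and
$|e^{t\Omega_j}|=1$. By dominated convergence, \eqref{flow} defines a continuous map
$\mathcal U\to C([-T,T];H^s_0)$ for every $T$.

The solution of Theorem \ref{lwp} depends continuously on its datum. By density, it
therefore coincides with \eqref{flow} for all smooth data in $\mathcal U$, and for all
data in $\mathcal U$ if $s>-\frac12$. This proves b). Real-valuedness and the bound of
Corollary \ref{apriori} pass to the limit. Finally, the argument of $\Theta^{-1}$ in
\eqref{flow} is a limit in $H^s_0$, uniformly on $\R$, of trigonometric polynomials in
$t$. Since $\Theta^{-1}$ is Lipschitz, $u$ is almost periodic.
\end{proof}

\begin{thebibliography}{99}

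\bibitem{AG} J. Adams and A. Gr\"unrock, \emph{Low regularity local well-posedness
for the zero energy Novikov-Veselov equation}, SIAM J. Math. Anal. \textbf{55} (2023).

\bibitem{Ang} Y. Angelopoulos, \emph{Well-posedness and ill-posedness results for
the Novikov-Veselov equation}, Commun. Pure Appl. Anal. \textbf{15} (2016).

\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain
lattice subsets and applications to nonlinear evolution equations I, II}, Geom.
Funct. Anal. \textbf{3} (1993).

\bibitem{B97} J. Bourgain, \emph{Periodic Korteweg de Vries equation with measures as
initial data}, Selecta Math. (N.S.) \textbf{3} (1997).

\bibitem{CCR} A. Chapouto, S. Correia, and J. P. Ramos, \emph{Local well-posedness for
the Novikov-Veselov equation at subcritical regularity}, arXiv:2611.18046 (2026).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao,
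\emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$},
J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{DKN} B. A. Dubrovin, I. M. Krichever, and S. P. Novikov, \emph{The
Schr\"odinger equation in a periodic field and Riemann surfaces}, Soviet Math. Dokl.
\textbf{17} (1976).

\bibitem{FKT} J. Feldman, H. Kn\"orrer, and E. Trubowitz, \emph{Riemann surfaces of
infinite genus}, CRM Monograph Series 20, Amer. Math. Soc., 2003.

\bibitem{GTV} J. Ginibre, Y. Tsutsumi, and G. Velo, \emph{On the Cauchy problem for
the Zakharov system}, J. Funct. Anal. \textbf{151} (1997).

\bibitem{KM} T. Kappeler and B. Mityagin, \emph{Estimates for periodic and Dirichlet
eigenvalues of the Schr\"odinger operator}, SIAM J. Math. Anal. \textbf{33} (2001).

\bibitem{KT} T. Kappeler and P. Topalov, \emph{Global wellposedness of KdV in
$H^{-1}(\T,\R)$}, Duke Math. J. \textbf{135} (2006).

\bibitem{KPV} C. E. Kenig, G. Ponce, and L. Vega, \emph{A bilinear estimate with
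applications to the KdV equation}, J. Amer. Math. Soc. \textbf{9} (1996).

\bibitem{Kr} I. M. Krichever, \emph{Spectral theory of two-dimensional periodic
operators and its applications}, Russian Math. Surveys \textbf{44} (1989).

\bibitem{Man} S. V. Manakov, \emph{The method of the inverse scattering problem, and
two-dimensional evolution equations}, Uspekhi Mat. Nauk \textbf{31} (1976).

\bibitem{Mol} L. Molinet, \emph{Sharp ill-posedness results for the KdV and mKdV
equations on the torus}, Adv. Math. \textbf{230} (2012).

\bibitem{MP} M. Music and P. Perry, \emph{Global solutions for the zero-energy
Novikov-Veselov equation by inverse scattering}, Nonlinearity \textbf{31} (2018).

\bibitem{NK} J. Nowicki-Koth, \emph{Strichartz estimates for the generalized
Zakharov-Kuznetsov equation on $\R\times\T$ and applications}, J. Differential
Equations \textbf{455} (2026).

\bibitem{Perry} P. Perry, \emph{Miura maps and inverse scattering for the
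Novikov-Veselov equation}, Anal. PDE \textbf{7} (2014).

\bibitem{TT} I. A. Taimanov and S. P. Tsarev, \emph{Two-dimensional rational solitons
and their blowup via the Moutard transformation}, Theoret. and Math. Phys.
\textbf{157} (2008).

\bibitem{TaTz} H. Takaoka and N. Tzvetkov, \emph{On 2D nonlinear Schr\"odinger
equations with data on $\R\times\T$}, J. Funct. Anal. \textbf{182} (2001).

\bibitem{VW} R. C. Vaughan and T. D. Wooley, \emph{Further improvements in Waring's
problem}, Acta Math. \textbf{174} (1995).

\bibitem{VN} A. P. Veselov and S. P. Novikov, \emph{Finite-zone, two-dimensional,
potential Schr\"odinger operators. Explicit formulas and evolution equations}, Soviet
Math. Dokl. \textbf{30} (1984).

\end{thebibliography}

\end{document}
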